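\documentclass[11pt,a4paper]{article}
\usepackage{microtype}
\usepackage{fullpage}
\usepackage{amsthm,amsmath,amssymb}

\newcommand\dsplit{\ensuremath{\textsc{Split}}}
\newcommand\dmerge{\ensuremath{\textsc{Merge}}}
\newcommand\dsearch{\ensuremath{\textsc{Search}}}
\newcommand\dshift{\ensuremath{\textsc{Shift}}}
\newcommand\dmakeset{\ensuremath{\textsc{MakeSet}}}
\newcommand\dfind{\ensuremath{\textsc{Find}}}
\newcommand\dundo{\ensuremath{\textsc{Undo}}}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}

\title{Mergeable Dictionaries in the Worst Case}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A mergeable dictionary stores sets of integers under predecessor search, split, and merge of arbitrarily interleaved sets. All operations can be supported in logarithmic amortized time, even together with shifts. We prove that amortization is necessary. In the cell-probe model with $\Theta(\lg n)$-bit words, merge or search takes $\Omega((\lg n/\lg\lg n)^2)$ time in the worst case. The bound is unconditional, allows Las Vegas randomization, and matches the highest bound known for any explicit dynamic problem. If merges can be undone, it holds for amortized time too. The proof is a short counting argument about dynamic set disjointness, and it gives the same bound for mergeable trees and for dynamic reachability.

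We also show that the worst case is far from linear in two natural settings. Without shifts, $\tilde O(\sqrt n)$ time per operation is possible, which is optimal under the OMv conjecture. If search is replaced by find, polylogarithmic time is possible even with shifts. With both search and shift, SETH rules out $O(n^{1-\varepsilon})$ time.
\end{abstract}

\section{Introduction}

In the \emph{mergeable dictionary} problem we store a collection of subsets of $\{1,\ldots,U\}$, of total size at most $n$, under the following operations.
\begin{itemize}
\item $\dsearch(G,j)$: Report $\max\{x\in G \mid x\le j\}$, or that there is no such key.
\item $\dsplit(G,j)$: Replace $G$ by two sets, holding its keys up to $j$ and its keys above $j$.
\item $\dmerge(A,B)$: Replace $A$ and $B$ by $A\cup B$. The sets may interleave in any way.
\item $\dmakeset(j)$: Create the set $\{j\}$.
\end{itemize}
A mergeable dictionary \emph{with shifts} also supports $\dshift(G,j)$, which adds $j$ to every key of $G$. Sets may be empty and may intersect. The problem arises in pattern matching on Lempel-Ziv compressed text~\cite{FT98}, in mergeable trees~\cite{GKSTW11}, and in union-split-find~\cite{Lai08}.

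Farach and Thorup~\cite{FT98} obtained $O(\lg n\lg U)$ amortized time, and Lai~\cite{Lai08} conjectured that two logarithmic factors are needed. Iacono and \"Ozkan~\cite{IO10} refuted the conjecture with an $O(\lg U)$ amortized bound, and Karczmarz~\cite{Kar16} gave a simple solution with tries. Bille, Ettienne, and G{\o}rtz~\cite{BEG19} obtained $O(\lg U)$ amortized time with shifts. For polynomial universes these results match an $\Omega(\lg n)$ lower bound~\cite{IO10,PD06}.

In all of these solutions a single \dmerge{} can take linear time. Bille et al.\ remark that this is unavoidable, and it is if every set must be held in one search tree. A general data structure, however, can postpone the interleaving and spread it over later operations. To our knowledge, nothing ruled out $O(\lg n)$ worst-case time for all operations, and no sublinear worst-case bound had been given.

Ruling out $O(\lg n)$ requires a super-logarithmic cell-probe lower bound, and few are known. Larsen~\cite{Lar12} proved $\Omega((\lg n/\lg\lg n)^2)$ for weighted range counting, which is still the highest bound we know for an explicit dynamic problem. His method needs answers that carry many bits about each of many groups of updates. A predecessor in a union comes from just one of the merged sets, and says of the others only that they miss an interval. For Boolean answers, Larsen, Weinstein, and Yu~\cite{LWY18} proved $\tilde\Omega(\lg^{3/2}n)$, and Larsen and Yu~\cite{LY23} proved the same bound for reachability under edge insertions. Ko~\cite{Ko26} recently reached $\Omega((\lg n/\lg\lg n)^2)$ for the inner product version of P\u{a}tra\c{s}cu's multiphase problem~\cite{Pat10}. Merging corresponds to the original version of that problem, which is about set disjointness.

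\subsection{Our Results}
Our main result is the following lower bound.

\begin{theorem}\label{thm:main}
Consider a deterministic or Las Vegas mergeable dictionary for disjoint subsets of $\{1,\ldots,n\}$ in the cell-probe model with words of $w\ge\lg n$ bits. If each \dmerge{} takes expected time at most $t_u\ge1$ and each \dsearch{} takes expected time at most $t_q\ge1$, then
$$t_q=\Omega\left(\left(\frac{\lg n}{\lg (w t_u)}\right)^2\right).$$
This holds even without \dsplit{} and \dshift{}. In particular, for $w=\Theta(\lg n)$ we have $\max(t_u,t_q)=\Omega((\lg n/\lg\lg n)^2)$.
\end{theorem}

Thus the logarithmic bounds of~\cite{IO10,Kar16,BEG19} cannot be made worst-case by any method. Up to $\lg\lg n$ factors, Lai's conjecture is true for worst-case time. The amortized bounds also cannot survive backtracking. Let \dundo{} revert the latest \dmerge{} that has not been reverted yet.

\begin{theorem}\label{thm:undo}
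In the same model, a mergeable dictionary with \dundo{} needs $\Omega((\lg n/\lg w)^2)$ expected amortized time per operation.
\end{theorem}

Both theorems follow from a lower bound for a Boolean set disjointness problem, which has further consequences.

\begin{corollary}\label{cor:other}
For $w=\Theta(\lg n)$, the following problems on $n$ nodes need $\Omega((\lg n/\lg\lg n)^2)$ time per operation, even with Las Vegas randomization:
\begin{enumerate}
\item mergeable trees with parent queries and no cuts, in the worst case;
\item single-source reachability in acyclic graphs, in the worst case under edge insertions, and amortized under edge insertions and deletions.
\end{enumerate}
\end{corollary}

The first problem has an $O(\lg n)$ amortized solution~\cite{GKSTW11}. The second item improves the bound of Larsen and Yu~\cite{LY23}.

We complement the lower bounds with data structures. In union-split-find the query is not \dsearch{} but $\dfind(e)$, which is given an element created by \dmakeset{} and reports its current set and key.

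\begin{theorem}\label{thm:upper}
There are deterministic data structures with the following worst-case times per operation:
\begin{enumerate}
\item $O(\sqrt n\lg U)$ for \dmakeset{}, \dsplit{}, \dmerge{}, and \dsearch{};
\item $O(\lg m\lg(mU))$ for \dmakeset{}, \dsplit{}, \dmerge{}, \dshift{}, and \dfind{}, where $m$ bounds the number of operations.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:cond}
Let $\varepsilon>0$. On the word RAM, no mergeable dictionary has worst-case time $n^{1/2-\varepsilon}\lg^{O(1)}U$ unless the OMv conjecture fails. No mergeable dictionary with shifts has worst-case time $n^{1-\varepsilon}\lg^{O(1)}U$ unless SETH fails.
\end{theorem}

So Theorem~\ref{thm:main} is probably not tight. We do not close this gap, as any higher unconditional bound would exceed all known dynamic lower bounds.

Like Larsen~\cite{Lar12}, we combine the epochs of Fredman and Saks~\cite{FS89} with cell sampling~\cite{PTW10}. The known obstacle is that, given a sample of the memory, one cannot tell which queries it answers correctly. From Ko and Weinstein~\cite{KW20} and Ko~\cite{Ko26} we take two ideas: use a random instance that is far larger than what the updates touch, and check a simulated query against the cells that were really written. Our new ingredient is a one-sided counting argument. We collect many update sequences that have the \emph{same} sample, so that each query has a single simulated run for all of them. The few addresses in this run identify many sequences that the query's set misses, and together those sequences cover half of the universe. This is too short a description of a random set.

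\subsection{Outline}
Section~\ref{sec:problem} defines the model and the disjointness problem. Section~\ref{sec:filters} introduces a combinatorial object called a filter and shows that some instances have none. Section~\ref{sec:extract} extracts a filter from any fast data structure. Section~\ref{sec:reductions} derives Theorems~\ref{thm:main} and~\ref{thm:undo} and Corollary~\ref{cor:other}. Sections~\ref{sec:upper} and~\ref{sec:cond} prove Theorems~\ref{thm:upper} and~\ref{thm:cond}.

\section{The Hitting Problem}\label{sec:problem}

\paragraph{Model} The memory has $2^w$ cells of $w$ bits. An operation knows only its arguments and the cells it reads. Its time is the number of reads and writes, called \emph{probes}. A Las Vegas data structure also has free access to a random string and never gives a wrong answer. We write $[k]=\{1,\ldots,k\}$.

\paragraph{Parameters} Given integers $n$, $w\ge\lg n$, and $t_u\ge1$, let
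$$
\beta=2^{10}w^2t_u,\quad \ell=\left\lfloor\frac{\lg n}{16\lg\beta}\right\rfloor,\quad d=8w^3,\quad B=8wd,\quad Q=\lfloor n^{3/4}\rfloor,\quad \delta=n^{-1/8}.
$$
We assume that $\ell\ge1$, since our bounds are trivial otherwise. It follows that
\begin{equation}\label{eq:par}
\beta\le\beta^\ell\le n^{1/16},\qquad \ell\le w,\qquad 8\ell d\le B\le n^{1/8}/2^{14}.
\end{equation}

\paragraph{Updates} There are $K=\sum_{i=1}^{\ell}\beta^i\le 2n^{1/16}$ updates. The $u$th update gives a value $x_u\in[B]$, and we say that it \emph{selects} the \emph{item} $(u,x_u)$. The updates are divided into \emph{epochs} $\ell,\ell-1,\ldots,1$, executed in this order, where epoch $i$ has $\beta^i$ updates. When we consider one epoch with $k$ updates, we number its items by $[k]\times[B]$. We identify its vector of values $x\in[B]^k$ with the set of $k$ items that it selects.

\paragraph{Queries} A \emph{table} for an epoch is a list $S_1,\ldots,S_Q$ of sets, each consisting of at most $d$ items of that epoch. An instance of the \emph{hitting problem} consists of one table for every epoch. After the updates, a query $j\in[Q]$ is a \emph{hit} if the $j$th set of some table contains a selected item, and a \emph{miss} otherwise. The data structure must report which is the case. The tables are fixed in advance, and the initial memory may depend arbitrarily on them and on the random string.

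\begin{theorem}\label{thm:hit}
There is an instance of the hitting problem with the following property. Let the values $x_u$ and the query $j$ be uniform and independent. If a Las Vegas data structure makes at most $t_u\beta^i$ expected probes in epoch $i$, for every $i$, then it makes more than $\ell^2/8$ expected probes in the query.
\end{theorem}

We prove this in the next two sections.

\section{Filters}\label{sec:filters}

Fix an epoch with $k$ updates, so $\beta\le k\le n^{1/16}$. A \emph{filter} for a table $S_1,\ldots,S_Q$ consists of
\begin{itemize}
\item a set $J\subseteq[Q]$ and, for each $j\in J$, a set $P_j$ of at most $w^2$ cell addresses, and
\item a set $X\subseteq[B]^k$ and, for each $x\in X$, a set $D_x$ of at most $16t_uk$ cell addresses.
\end{itemize}
We say that $j\in J$ \emph{passes} $x\in X$ if $P_j\cap D_x=\emptyset$. We require three properties.
\begin{enumerate}
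\item[(F1)] $|X|\ge 2^{-k/2}B^k$.
\item[(F2)] If $j$ passes $x$, then $S_j\cap x=\emptyset$.
\item[(F3)] Every $x\in X$ is passed by at least $\delta Q$ indices $j\in J$.
\end{enumerate}
In Section~\ref{sec:extract}, $P_j$ will be the cells that query $j$ probes in one fixed approximation of the memory, and $D_x$ will contain the cells where that approximation is wrong. Here no data structure is involved. We first show that a set as large as $X$ contains vectors that are well spread.

\begin{lemma}\label{lem:cover}
Let $X$ satisfy (F1) and let $q\le n$. There is a sequence $x^1,\ldots,x^q$ of vectors in $X$ such that any $4B$ of its terms together contain at least $kB/2$ items.
\end{lemma}
\begin{proof}
Let $Z$ be a set of fewer than $kB/2$ items, and let $z_u$ of them have first coordinate $u$. By the inequality of arithmetic and geometric means, the number of $x\in[B]^k$ with $x\subseteq Z$ is $\prod_u z_u\le(B/2)^k$. By (F1), a uniform $x\in X$ is contained in $Z$ with probability at most $2^{-k/2}$.

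Draw $x^1,\ldots,x^q$ from $X$ uniformly and independently. There are at most $2^{kB}$ choices of $Z$ and at most $q^{4B}$ choices of $4B$ terms. Hence the sequence fails with probability at most
$$2^{kB}\,q^{4B}\,2^{-2kB}=\bigl(q\,2^{-k/4}\bigr)^{4B}.$$
This is less than $1$, because $q\le n\le 2^w$ and $k\ge\beta>4w$.
\end{proof}

\begin{lemma}\label{lem:nofilter}
There is a table that has no filter.
\end{lemma}
\begin{proof}
Let $q=\lceil 8B/\delta\rceil$ and $r=\lceil\delta Q/2\rceil$. By~\eqref{eq:par} we have $q\le n^{1/4}$ and $r\ge n^{5/8}/4\ge n^{3/8}$.

A \emph{witness} consists of $q$ pairs $(x^a,D^a)$ and $r$ pairs $(j,P_j)$ with distinct $j\in[Q]$. Here $x^a\in[B]^k$, and $D^a$ and $P_j$ are sets of at most $16t_uk$ and $w^2$ addresses, respectively. For each of the $r$ listed indices $j$ we require that the set
$$Z_j=\bigcup\,\{x^a\mid P_j\cap D^a=\emptyset\}$$
has at least $kB/2$ items. Note that this definition does not refer to a table. A witness \emph{fits} a table if $S_j\cap Z_j=\emptyset$ for all listed $j$.

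\paragraph{A filter gives a witness that fits} Given a filter, take $x^1,\ldots,x^q$ from Lemma~\ref{lem:cover} and let $D^a=D_{x^a}$. By (F3) there are at least $\delta Qq$ pairs $(j,a)$ such that $j$ passes $x^a$. The indices $j$ that are in fewer than $4B$ such pairs account for at most $4BQ\le\delta Qq/2$ of them. Every other index is in at most $q$ pairs. Hence at least $r$ indices pass $4B$ or more terms of the sequence, and we list $r$ of them. For each, Lemma~\ref{lem:cover} gives $|Z_j|\ge kB/2$, and (F2) gives $S_j\cap Z_j=\emptyset$.

\paragraph{There are few witnesses} A set of at most $s$ addresses can be written in $s(w+1)$ bits. Thus a pair $(x^a,D^a)$ takes at most
$$kw+16t_uk(w+1)\le k\beta\le n^{1/8}$$
bits, and a pair $(j,P_j)$ takes at most $w+w^2(w+1)\le3w^3$ bits. A witness therefore has a fixed-length encoding of at most $n^{3/8}+3w^3r\le4w^3r=dr/2$ bits.

\paragraph{A random table is unlikely to have one that fits} Form each $S_j$ by drawing $d$ items uniformly, with all draws independent. A fixed witness fits only if $dr$ of the draws each avoid a fixed set containing at least half of the items. This has probability at most $2^{-dr}$. So some witness fits with probability at most $2^{dr/2}2^{-dr}<1$. A table that no witness fits has no filter.
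\end{proof}

\section{From Data Structures to Filters}\label{sec:extract}

We now prove Theorem~\ref{thm:hit}. Give every epoch a table from Lemma~\ref{lem:nofilter}. Suppose that a data structure satisfies the bounds on the epochs and makes at most $\ell^2/8$ expected probes in the query. We construct a filter for one of the tables, which is a contradiction.

\subsection{Choosing an Epoch}
Let $W_i$ be the set of cells whose last write before the query is in epoch $i$. These sets are disjoint. Hence for some $i$ the query probes at most $\ell/8$ cells of $W_i$ in expectation. Fix this $i$, and let $k=\beta^i$ and $W=W_i$. Let $N$ be the set of cells written in the later epochs $i-1,\ldots,1$. The expected size of $W$ is at most $t_uk$, and that of $N$ is at most $t_u\sum_{h<i}\beta^h\le2t_uk/\beta$.

Call an outcome \emph{good} if
\begin{enumerate}
\item[(G1)] the query is a miss,
\item[(G2)] the query makes at most $w^2$ probes,
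\item[(G3)] the query probes at most $\ell$ cells of $W$, and
\item[(G4)] $|W|\le16t_uk$ and $|N|\le32t_uk/\beta$.
\end{enumerate}
Each item is selected with probability $1/B$, so (G1) fails with probability at most $\ell d/B\le1/8$. By Markov's inequality and $\ell\le w$, each of the other three conditions fails with probability at most $1/8$. Thus the outcome is good with probability at least $1/2$.

Fix the random string and the values of all epochs other than $i$ so that this probability remains at least $1/2$. What is left is the vector $x\in[B]^k$ of epoch $i$ and the query $j$. The memory $M_0$ at the start of epoch $i$ is now fixed. The sets $W$ and $N$, and the memory $M_x$ after the last update, depend only on $x$.

Let $X_0$ be the set of vectors $x$ for which at least $Q/4$ queries give a good outcome. Then $|X_0|\ge B^k/4$, and every $x\in X_0$ satisfies (G4).

\subsection{Sketching the Memory}
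Let $x\in X_0$. Partition $W$ into $\beta\ell$ parts, possibly empty, each with at most $\lceil16t_uk/(\beta\ell)\rceil$ cells. By (G3), the cells of $W$ probed by a good query lie in some $\ell$ of the parts. There are at most $(e\beta)^\ell$ ways to choose $\ell$ parts. So there is a union $C$ of $\ell$ parts such that at least
\begin{equation}\label{eq:resolved}
\frac Q4\,(e\beta)^{-\ell}\ \ge\ Q\beta^{-2\ell}\ \ge\ \delta Q
\end{equation}
good queries probe no cell of
$$D_x=W\setminus C .$$

The \emph{sketch} of $x$ is the memory that agrees with $M_x$ on $C\cup N$ and with $M_0$ everywhere else. A cell outside $W\cup N$ has not been written since the start of epoch $i$. Hence the sketch agrees with $M_x$ on every cell outside $D_x$.

Since $k\ge\beta$ and $\ell\le w$, we have
$$|C\cup N|\le 48t_uk/\beta+\ell\le49wt_uk/\beta .$$
At most $(2^{2w}+1)^s\le2^{3ws}$ memories differ from $M_0$ in at most $s$ cells. The number of different sketches is therefore at most $2^{147w^2t_uk/\beta}\le2^{k/4}$.

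\subsection{The Filter}
Let $M$ be the most common sketch, and let $X$ be the set of vectors in $X_0$ whose sketch is $M$. Run each query on the memory $M$. Let $J$ be the set of queries that stop within $w^2$ probes and report a miss, and for $j\in J$ let $P_j$ be the set of cells probed. The sets $P_j$ and $D_x$ have the sizes required of a filter. We check the three properties.

For (F1), we have $|X|\ge2^{-k/4}B^k/4\ge2^{-k/2}B^k$.

For the other two, let $x\in X$. The memories $M$ and $M_x$ agree outside $D_x$. So if a query avoids $D_x$ when run on one of them, it makes the same probes and gives the same answer on the other.

If $j$ passes $x$, then query $j$ avoids $D_x$ on $M$ and reports a miss. It therefore reports a miss on $M_x$, which is the true memory. The data structure is never wrong, so $S_j\cap x=\emptyset$. This is (F2).

Each of the good queries counted in~\eqref{eq:resolved} avoids $D_x$ on $M_x$, and by (G1) and (G2) it reports a miss within $w^2$ probes. It does the same on $M$, so it belongs to $J$ and passes $x$. This is (F3).

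The table of epoch $i$ thus has a filter, contrary to its choice. This proves Theorem~\ref{thm:hit}.

\section{Lower Bounds for Merging}\label{sec:reductions}

In the reductions we keep the handles of the sets in a table in memory. This costs $O(1)$ probes per operation, which we absorb in the time bounds.

\subsection{Mergeable Dictionaries}\label{sec:dict}
Take the instance from Theorem~\ref{thm:hit}. Reserve a \emph{block} of $\ell d$ consecutive keys for each query $j$. For each item $(u,b)$ create a set $A_{u,b}$. Whenever $(u,b)$ belongs to the $j$th set of its table, put an unused key from block $j$ in $A_{u,b}$. Also give each $A_{u,b}$ a private key larger than all blocks, and create a set $G$ containing one key that is larger still. The sets are disjoint, and by~\eqref{eq:par} we need at most $Q\ell d+KB+1\le n$ keys. The memory after building these sets is the initial memory.

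We perform update $u$ by $G\leftarrow\dmerge(G,A_{u,x_u})$. We answer query $j$ by searching $G$ for the last key of block $j$. The query is a hit exactly when the result lies in block $j$. Theorem~\ref{thm:hit} gives $t_q=\Omega(\ell^2)$, and $\ell=\Theta(\lg n/\lg(wt_u))$. This proves Theorem~\ref{thm:main}.

\subsection{Lifting the Worst-Case Assumption}\label{sec:undo}
Suppose that \dundo{} is supported, and that every sequence of $m$ operations from the empty collection takes at most $mt$ expected probes. We may assume $t\le w^2$, since otherwise Theorem~\ref{thm:undo} holds. Take the instance from Theorem~\ref{thm:hit} for $t_u=21w^3$. An amortized structure could spend much of its time in the last epochs. As in~\cite{PD06}, we prevent this by hiding where the epochs are.

Consider \emph{steps} $1,\ldots,2K$ and sets $A_{s,b}$ for $s\in[2K]$ and $b\in[B]$. For every \emph{offset} $o\in\{0,\ldots,K-1\}$ make a copy of the construction above with its own blocks, in which item $(u,b)$ is represented by $A_{o+u,b}$. The copies share $G$ and the private keys. We need at most $KQ\ell d+2KB+1\le n$ keys, and at most $2n$ operations to build the sets.

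A \emph{round} performs the $2K$ steps and then undoes its merges. Step $s$ merges $A_{s,b}$ into $G$ for a uniform $b$. If $s-K$ is an offset, the step then asks a uniform query of copy $s-K$. A round has $5K$ operations. Run $n$ rounds with independent choices. There are at most $7nK$ operations in total, so some round has expected cost at most $7Kt$. Fix that round.

For a uniform offset $o$, a given step lies in epoch $i$ of copy $o$ with probability at most $\beta^i/K$. So the expected cost of the steps in this epoch, averaged over $o$, is at most $7t\beta^i$. Likewise, the expected cost of the query of copy $o$ is at most $7t$ on average. By Markov's inequality and a union bound, there is an offset for which the query has expected cost at most $21t$, and every epoch $i$ has expected cost at most $21\ell t\beta^i\le t_u\beta^i$.

For this offset, steps $o+1,\ldots,o+K$ form a Las Vegas data structure for the hitting problem. All earlier choices, and the queries asked for other copies, are part of its random string. Those other queries count as part of the updates. Theorem~\ref{thm:hit} gives $21t>\ell^2/8$ with $\ell=\Theta(\lg n/\lg w)$. This proves Theorem~\ref{thm:undo}.

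\subsection{Mergeable Trees and Reachability}
A mergeable forest~\cite{GKSTW11} consists of rooted trees in which labels increase away from the root. The operation $\mathit{merge}(v,v')$ interleaves the paths from $v$ and $v'$ to their roots in order of label. Represent each set of Section~\ref{sec:dict} by a path. Its private key is its leaf, and the private key $g$ of $G$ remains the leaf of $G$ throughout. An update merges $g$ with the leaf of $A_{u,x_u}$. For each $j$, add an isolated node $v_j$ whose label comes directly after block $j$. Query $j$ calls $\mathit{merge}(v_j,g)$ and tests whether $v_j$ has a parent in block $j$. Theorem~\ref{thm:hit} gives the first part of Corollary~\ref{cor:other}.

For reachability, create a source, a node for each set $A_{u,b}$, and a node for each block. Add an edge from each set to every block in which it has a key. Merging a set into $G$ corresponds to inserting an edge from the source to that set, and \dundo{} corresponds to deleting it. A query is a hit exactly when its block is reachable from the source. The arguments of Sections~\ref{sec:dict} and~\ref{sec:undo} now give the second part.

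\section{Worst-Case Data Structures}\label{sec:upper}

We prove Theorem~\ref{thm:upper}. We let every update, including \dshift{}, give fresh names to the sets it outputs.

\subsection{Supporting Search}
Following Karczmarz~\cite{Kar16}, store each set as a binary trie of depth $\lceil\lg U\rceil$. The operations \dmakeset{}, \dsplit{}, and \dsearch{} take $O(\lg U)$ time and create $O(\lg U)$ nodes. A \dmerge{} recurses on the nodes present in both tries and discards one copy of each, so its time is $O(1)$ plus $O(1)$ per discarded node. There are $O(n\lg U)$ nodes at any time. Hence any $k$ consecutive updates take $O((n+k)\lg U)$ time.

Divide the updates into phases of $k=\lceil\sqrt n\rceil$, and keep two copies of the tries. During phase $p$, one copy is idle and reflects all phases up to $p-2$. The other executes phases $p-2$ and $p-1$ in the background, at a cost of $O(\sqrt n\lg U)$ per update. At the end of the phase the copies exchange roles. At most $2k$ updates are \emph{pending}, meaning that the idle copy does not reflect them.

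Let $\pi_H(j)$ be the answer to $\dsearch(H,j)$, with $-\infty$ for no key. To answer $\dsearch(G,j)$, we compute $\pi_H(j)$ for $G$ and for every set $H$ named in a pending update, in order of creation.
\begin{itemize}
\item If $H$ is in the idle copy, search its trie. If $H$ comes from a pending \dmakeset{}, compare its key with $j$.
\item If $H=\dmerge(A,B)$, then $\pi_H(j)=\max(\pi_A(j),\pi_B(j))$.
\item If $H$ is the upper part of $\dsplit(F,y)$, then $\pi_H(j)$ is $\pi_F(j)$ if this exceeds $y$, and $-\infty$ otherwise.
\item If $H$ is the lower part of $\dsplit(F,y)$, then $\pi_H(j)=\pi_F(\min(j,y))$.
\end{itemize}
For the last case, every $\dsplit(F,y)$ computes and stores $\pi_F(y)$ by one \dsearch{} when it is issued. A \dsearch{} thus takes $O(k\lg U)$ time, which proves the first part of the theorem.

\subsection{Supporting Shift and Find}
Call the pair of an element's set and key its \emph{position}. Updates move an element according to its position alone, so we need not know which positions are occupied.

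\begin{lemma}\label{lem:batch}
Given $k$ consecutive updates, we can build in $O(k\lg(kU))$ time a structure that maps a position before the updates to the position after them in $O(\lg(kU))$ time.
\end{lemma}
\begin{proof}
For a set $G$, let $R_G$ be an array of length $U$ with $R_G[x]=(H,s)$ if position $(G,x)$ ends as $(H,x+s)$. We store these arrays as persistent AVL trees with shared subtrees, as in Rytter's grammars~\cite{Ryt03}. Each node holds its number of leaves and an offset that is added to $s$ in all leaves below it. The trees have height $O(\lg U)$. Access, subarray, concatenation, adding to all offsets, and creating a constant array each take $O(\lg U)$ time.

If no update consumes $G$, then $R_G$ is the constant array $(G,0)$. Process the updates in reverse order. If $\dsplit(G,j)$ outputs $A$ and $B$, let $R_G=R_A[1..j]\,R_B[j+1..U]$. If $\dmerge(A,B)$ outputs $G$, let $R_A=R_B=R_G$. If $\dshift(G,j)$ outputs $H$, let $R_G$ be $R_H$ rotated left by $j$ with $j$ added to all offsets. Entries that wrap around are never used, since keys stay in the universe. Finally, store the names of the consumed sets in a balanced search tree. A position in any other set is mapped to itself.
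\end{proof}

We make this dynamic with the logarithmic method~\cite{BS80,OL81}. A \emph{batch of level $h$} is a run of $2^h$ updates that ends at a multiple of $2^h$. We build the structure of Lemma~\ref{lem:batch} for a batch during the next $2^h$ updates, or at once if $h=0$. This costs $O(\lg(mU))$ per level per update.

After $T$ updates, let $p_0=T$ and $p_h=\max(0,2^h(\lfloor T/2^h\rfloor-1))$ for $h\ge1$. All batches of level $h$ that end by time $p_h$ are ready. Both $p_h$ and $p_{h+1}$ are multiples of $2^h$, and $0\le p_h-p_{h+1}<2^{h+2}$. So the $T$ updates are partitioned into ready batches, at most three of each level. To answer $\dfind(e)$, start with the position at which $e$ was created and apply these batches in order. Batches that precede the creation of $e$ do not name its set and leave the position unchanged. This takes $O(\lg m\lg(mU))$ time and completes the proof of Theorem~\ref{thm:upper}.

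\section{Conditional Lower Bounds}\label{sec:cond}

Both reductions use the standard fact that a data structure with worst-case bounds can be rolled back, by logging its writes, in the time it took to run forward.

\paragraph{Without shifts} In the OMv problem we are given a Boolean $N\times N$ matrix and then $N$ vectors, and must output each Boolean matrix-vector product before seeing the next vector. The OMv conjecture~\cite{HKNS15} states that this cannot be done in $O(N^{3-\varepsilon})$ time for any $\varepsilon>0$.

Make a set for each column $u$, containing the key $(j-1)N+u$ for every row $j$ with a $1$ in that column. Given a vector, merge the nonempty sets of the columns that it selects. Entry $j$ of the product is $1$ exactly when searching for $jN$ returns a key above $(j-1)N$. Then roll back. This is $O(N^2)$ operations in total, with $n,U\le N^2$. Time $n^{1/2-\varepsilon}\lg^{O(1)}U$ per operation would solve OMv in $\tilde O(N^{3-2\varepsilon})$ time.

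\paragraph{With shifts} SETH implies that for every $\varepsilon>0$ there is a constant $c$ for which the following problem cannot be solved in $O(N^{2-\varepsilon})$ time~\cite{Wil05}: given two lists of $N$ binary vectors of dimension $D=\lceil c\lg N\rceil$, decide whether some vector of the first is orthogonal to some vector of the second.

Read each vector $a$ of the first list as an integer, and store the keys $a+1$ in one set $G$. For a vector $y$ of the second list, do the following for $b=D-1,\ldots,0$. Split $G$ at $2^b$. If $y_b=1$, let $G$ be the lower part. Otherwise shift the upper part by $-2^b$, and let $G$ be its merge with the lower part. By induction, $G$ now holds the keys $(a\bmod2^b)+1$ for those $a$ that share no $1$ with $y$ in positions $b$ and above. At the end, $\dsearch(G,1)$ finds a key exactly when some $a$ is orthogonal to $y$. Then roll back.

This is $O(ND)$ operations in total, with $n\le N$ and $U=2^D$. Time $n^{1-\varepsilon}\lg^{O(1)}U$ per operation would solve the problem in $\tilde O(N^{2-\varepsilon})$ time for every $c$. This proves Theorem~\ref{thm:cond}.

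\end{document}
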